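# SMOOTH STOPPING BOUNDARIES FOR DEGENERATE DIFFUSIONS AND THE ADAPTIVE DISORDER PROBLEM

Claude

*Autonomous unpublished manuscript*

When the law of the observations after a disorder is unknown, Bayesian quickest detection leads to the optimal stopping of a process with many coordinates and few sources of noise. The classical regularity theory of free boundaries does not cover such processes.

We prove that, for a hypoelliptic diffusion with additive noise, the optimal stopping boundary is infinitely differentiable near every regular point, and so is the value function up to the boundary. The dimensions of the state and of the noise are arbitrary.

The method also works in infinite dimensions. For a Wiener process whose drift after the disorder is positive and bounded, with an arbitrary prior, the Bayes rule is the first passage across a $C^\infty$ hypersurface in a Banach space. For a symmetric two-point prior the boundary is smooth away from one point, at which smooth fit can fail.

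Poisson observations behave differently. We disprove both parts of a conjecture of Bayraktar, Dayanik and Karatzas, and show that their optimal stopping boundary can have a corner.

**1. Introduction and synopsis.** An observed process changes its law at a hidden time $\theta$. The new law depends on a hidden parameter $\Lambda$, such as the new rate of a Poisson process or the new drift of a Wiener process. The variable $\Lambda$ has prior $\nu$ and is independent of $\theta$, and $\mathbb P\{\theta>t\}=(1-\pi)e^{-\lambda t}$ for $t\ge0$. One seeks a stopping time $\tau$ of the observations with the smallest Bayes risk

$$\mathbb P\{\tau<\theta\}+c\,\mathbb E(\tau-\theta)^+. \tag{1.1}$$

Bayraktar, Dayanik and Karatzas [1] reduced the Poisson version to optimal stopping for a statistic that is infinite-dimensional in general, and $k$-dimensional if $\nu$ has $k$ atoms. They solved a case with two atoms. They also asked when the value function solves its free-boundary problem in the classical sense, and stated a conjecture on which their description of the boundary depends. The Wiener version was studied asymptotically by Beibel [2].

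In both versions a single noise drives every coordinate of the statistic. For Wiener observations the generator is therefore degenerate, and in general it is not even parabolic. Operators of the same type occur in multichannel detection [11] and in the pricing of American options on averages [12].

For elliptic and parabolic operators, the work of Caffarelli [5] and of Kinderlehrer and Nirenberg [14] shows that the free boundary is smooth near its regular points. Much less is known for more degenerate operators. Peskir [16] proved continuity of the boundary for two-dimensional diffusions. De Angelis and Stabile [10] gave conditions for Lipschitz continuity, and De Angelis and Peskir [9] gave conditions for smooth fit. Ernst, Mei and Peskir [11] characterized a hypoelliptic detection boundary by an integral equation. For Kolmogorov operators, Frentz, Nyström, Pascucci and Polidoro [12] studied the regularity of the solution. Bowman [4] showed, under a thickness condition, that the boundary for the model Kolmogorov operator is Lipschitz in the diffusing variables and $\frac12$-Hölder in the others. For a different class, the sub-Laplacians of step two, $C^{1,\alpha}$ regularity is proved in [7]. We know of no earlier $C^\infty$ theorem for Kolmogorov operators or in infinite dimensions.

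Our results are the following.

- For a hypoelliptic diffusion with additive noise, Theorem 2.1 characterizes, among boundary points with positive running cost, those near which the boundary is $C^\infty$ and transversal to the noise. A cone condition at the point itself is necessary and sufficient. In particular, a boundary that is a Lipschitz graph in a noise direction is smooth there.
- In the Wiener disorder problem with finitely many drifts in an open half-space, the whole boundary is smooth (Theorem 5.2). For the drifts $\pm1$ there is one exceptional point, and smooth fit fails there if $\lambda+c<\sqrt6-2$ (Theorem 5.3).
- For every prior on a bounded interval of positive drifts, the infinite-dimensional free-boundary problem has the value function as a classical solution, with a $C^\infty$ boundary (Theorem 6.1).
- The conjecture of [1] is false, and the Poisson boundary need not be $C^1$ (Theorem 7.1).

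The proof of smoothness alternates two steps. Suppose that the value function is of class $C^s$ up to the boundary. The equation gives one more derivative in the directions of the noise, and interpolation passes a fraction of this gain to all directions. Because the value function vanishes to second order at the boundary, it then has polynomial expansions of order greater than $s$ at boundary points. In the second step, several copies of the process, driven by the same noise, carry these expansions into the continuation region. Estimating derivatives by such a coupling is a standard device of Krylov [15]. The alternation of the two steps is the new ingredient.

We do not treat noncommuting noise fields, nor priors with infinitely many drifts of both signs.

Sections 2–4 contain the general theorem, Sections 5 and 6 the Wiener disorder problem, and Section 7 the Poisson problem. Some proofs are deferred to the Appendix.

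**2. Problem description.** Write $p=(x,z)\in\mathbb R^d\times\mathbb R^n$. We identify $\mathbb R^d$ with $\mathbb R^d\times\{0\}$ and call its vectors *noise directions*. Let $W$ be a standard Wiener process in $\mathbb R^d$, and let

$$X_t(p)=p+\int_0^tB(X_s(p))\,ds+W_t,\qquad \mathcal A\triangleq\tfrac12\Delta_x+B\cdot\nabla. \tag{2.1}$$

Time may be one of the coordinates of $z$. Every smooth diffusion with commuting, linearly independent noise fields takes this form in local coordinates.

Fix an open set $O$, a discount rate $\lambda\ge0$ and a running cost $g$. The functions $B$ and $g$ are $C^\infty$. Since our question is local, we take them and their derivatives to be bounded. We assume *Hörmander's condition*: the fields $\partial_{x_1},\dots,\partial_{x_d},B\cdot\nabla$ and their iterated brackets span $\mathbb R^{d+n}$ at each point of $O$.

Let $u:O\to[0,\infty)$ be locally Lipschitz. Put $\mathbf C\triangleq\{u>0\}$ and $\mathbf\Gamma\triangleq\{u=0\}$, and let $\tau(p)$ be the first entry time of $X(p)$ into $\mathbf\Gamma$. We assume that

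$$u(p)\ge\mathbb E\Big[e^{-\lambda\sigma}u(X_\sigma(p))-\int_0^\sigma e^{-\lambda t}g(X_t(p))\,dt\Big],\quad\text{with equality if }\sigma\le\tau(p), \tag{2.2}$$

for every bounded stopping time $\sigma$ up to which $X(p)$ stays in a compact subset of $O$. This is the dynamic programming principle [17]. It holds for $u=-V$, where $V=\inf_\tau\mathbb E\int_0^\tau e^{-\lambda t}g(X_t)\,dt$. It also holds for the excess of a value function over a smooth reward $f$, with $g=(\lambda-\mathcal A)f$.

The functions $u(\cdot,z)$ are the *sections* of $u$. *Smooth fit* holds at $p_0\in\partial\mathbf C$ if the Lipschitz constant of $u$ on the ball of radius $r$ about $p_0$ tends to zero with $r$.

THEOREM 2.1. *Let $p_0=(x_0,z_0)\in O\cap\partial\mathbf C$ and $g_0\triangleq g(p_0)>0$. The following are equivalent.*

(i) *Smooth fit holds at $p_0$, and $\{x:u(x,z_0)=0\}$ has positive upper Lebesgue density at $x_0$.*

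(ii) *$\mathbf\Gamma$ contains a truncated open cone of $\mathbb R^{d+n}$ with vertex $p_0$ whose axis is a noise direction.*

(iii) *After a rotation of $\mathbb R^d$, we have $\mathbf C=\{x_d>b(x_1,\dots,x_{d-1},z)\}$ near $p_0$ with $b\in C^\infty$, and $u$ is $C^\infty$ in $\mathbf C$ up to this boundary.*

We call such points *regular*. Clearly (iii) implies (ii). The other implications are proved in Sections 3 and 4.

The letters $K$ and $\kappa$ denote large and small positive constants, which may change from line to line. Since the noise is additive, there are deterministic bounds

$$|D^jX_t|\le K_j,\qquad |DX_t-\mathrm{Id}|\le Kt,\qquad j\ge1,\ t\le1. \tag{2.3}$$

Put $\sigma_r\triangleq r^2\wedge\inf\{t:|W_t|=r\}$. Optional sampling for $|W_t|^2-dt$ gives, for every stopping time $\tau$,

$$\mathbb P\{\sigma_r<\tau\}\le(1+d)\,r^{-2}\,\mathbb E[\tau\wedge\sigma_r]. \tag{2.4}$$

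2.1. *Three classical tools.* The first is interior regularity with a rate. Its derivation from the subelliptic estimate is in the Appendix.

LEMMA 2.2. *In $\mathbf C$, the function $u$ is $C^\infty$ and satisfies $(\mathcal A-\lambda)u=g$. For each $m$ there is $N\ge2$ such that $|D^ju(p)|\le K\operatorname{dist}(p,\mathbf\Gamma)^{-N}$ for $j\le m$ and $p\in\mathbf C$ near $p_0$.*

For noninteger $s>0$, the class $C^s$ consists of the functions with bounded derivatives up to order $\lfloor s\rfloor$, the last of which is Hölder with exponent $s-\lfloor s\rfloor$. The second tool is the theory of the obstacle problem for the Laplacian.

PROPOSITION 2.3. *Let $v\ge0$ be bounded and continuous in the unit ball of $\mathbb R^d$, with $\Delta v=G\mathbf 1_{\{v>0\}}$ and $\kappa\le G\le K$.*

(a) *If $v(0)=0$, then $v(x)\le K'|x|^2$ for $|x|\le\frac12$, where $K'$ depends only on $d$ and $K$. If $v(0)>0$, then $\sup_{|x|\le r}v\ge\kappa r^2/(2d)$ for $r<1$.*

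(b) *Suppose that the equation holds in all of $\mathbb R^d$ with $G\equiv2g_0$, and that $v$ grows at most quadratically. Then $v$ is convex. If also $0\in\partial\{v>0\}$ and $\{v=0\}$ has positive measure, then $r^{-2}v(rx)\to g_0((\mathbf e\cdot x)^+)^2$ locally uniformly along a sequence $r\downarrow0$, for some unit vector $\mathbf e$.*

(c) *Suppose that $\{v>0\}$ is the region above a Lipschitz graph through $0$, and that $G\in C^{s-1}$ there, for a noninteger $s>1$. Then, near $0$, the graph is $C^s$ and $v\in C^{s+1}(\{v>0\})$. The neighborhood and the norms are controlled by $d,s,\kappa,\sup v,\|G\|_{C^{s-1}}$ and the Lipschitz constant.*

For (a) and (b) see [6]. Part (c) combines [3, 5, 14] with the Schauder estimates; see also [18] for its quantitative use. When $d=1$, all three parts follow by integrating twice.

The third tool concerns the $m$th difference $\Delta_h^m$ with step $h$.

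LEMMA 2.4. *Let $\Omega$ be the region above a Lipschitz graph, let $s>0$ be noninteger, and let $m>s$ be an integer. A bounded continuous function $f$ is in $C^s(\Omega)$ near a boundary point if and only if $|\Delta_h^mf(p)|\le K|h|^s$ for all nearby segments $[p,p+mh]\subset\Omega$. Its norm is then bounded by a multiple of $K+\sup|f|$. The multiple depends only on $s$, $m$, the dimension, the Lipschitz constant and the neighborhoods. Moreover, $f$ has Taylor expansions with remainder $O(|p-q|^s)$ at all nearby $q\in\operatorname{cl}(\Omega)$.*

On a fixed truncated cone this is the description of Hölder spaces by differences [19]. Apply it to translates of one cone lying in $\Omega$. The translates with vertices $p$ and $q$ share a point within $K|p-q|$ of both, which gives the lemma.

**3. The structure of the stopping region.** We first show that the cone condition implies smooth fit, by an argument of the kind used in [9].

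LEMMA 3.1. *Condition* (ii) *implies* (i).

PROOF. The density condition is immediate. For small $t$ we have $X_t(p_0)=p_0+W_t+O(t)$, so $X_t(p_0)$ lies in the open cone with probability at least $\kappa$. By Blumenthal's zero–one law, $X(p_0)$ visits this cone at arbitrarily small times. Continuity in the initial point gives $\tau(p)\to0$ almost surely as $p\to p_0$.

Fix a small $r$, and apply (2.2) at $p$ and at $p'$ with the same time $\sigma=\tau(p)\wedge\sigma_r$. Since $u\ge0$, and $u(X_\sigma(p))=0$ when $\sigma=\tau(p)$, we obtain

$$u(p)-u(p')\le K|p-p'|\big(\mathbb P\{\sigma_r<\tau(p)\}+\mathbb E\sigma\big).$$

The last factor tends to zero as $p\to p_0$. □

LEMMA 3.2. *Suppose that smooth fit holds at $p_0$ and $g_0>0$. Near $p_0$, every section satisfies*

$$\Delta_xu=G\mathbf 1_{\mathbf C},\qquad G\triangleq2(g+\lambda u-B\cdot\nabla u), \tag{3.1}$$

*and $G(p)\to2g_0$ as $p\to p_0$ in $\mathbf C$. Moreover, $\sup_{|x-x_0|\le r}u(x,z_0)\ge\kappa r^2$ for small $r$.*

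PROOF. Lemma 2.2 gives the equation in $\mathbf C$, and smooth fit gives the limit of $G$. A section $v$ is nonnegative, and subharmonic where it is positive. Hence it is subharmonic.

On the other hand, (2.2) and Lipschitz continuity give $\mathbb Ev(x+W_{t\wedge\sigma_r})\le v(x)+Kt$. Thus $0\le\Delta v\le K$ in distributions. It follows that $v\in W^{2,q}_{\rm loc}$ for all finite $q$, and that $\Delta v=0$ almost everywhere on $\{v=0\}$. This proves (3.1).

For the last assertion, apply Proposition 2.3(a) at points of $\mathbf C$ tending to $p_0$. □

The next proof adapts Caffarelli's directional monotonicity argument [6] to the flow (2.1).

PROPOSITION 3.3. *Under* (i), *there is a noise direction $\mathbf e$ such that, near $p_0$, the function $u$ is nondecreasing in every direction of $\mathbb R^{d+n}$ sufficiently close to $\mathbf e$. Consequently, $\mathbf C$ is locally the region above a Lipschitz graph in the direction $\mathbf e$.*

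PROOF. By Lemma 3.2 and Proposition 2.3(a), the functions $r^{-2}u(x_0+rx,z_0)$ are bounded in $C^{3/2}$ on every ball. Take a limit along radii that realize the positive density. The limit solves the equation of Proposition 2.3(b), has $0$ as a free-boundary point, and vanishes on a set of positive measure.

Fix $\varepsilon>0$. By Proposition 2.3(b) and a diagonal argument, there are a unit vector $\mathbf e$ and arbitrarily small $r$ for which

$$|u-H|\le\varepsilon r^2,\qquad|\nabla_x(u-H)|\le\varepsilon r,\qquad H(x)\triangleq g_0\big((\mathbf e\cdot(x-x_0))^+\big)^2,$$

on $\{|x-x_0|\le4r,\ z=z_0\}$. The same can be arranged on

$$Q\triangleq\{|x-x_0|\le4r,\ |z-z_0|\le(2+\sup|B|)r^2\}.$$

Indeed, by smooth fit these sections differ from one another by $o(r^2)$, and their rescalings are bounded in $C^{3/2}$. Since $\partial_{\mathbf e}H\ge H/(2r)$ on $Q$,

$$\partial_{\mathbf e}u-\frac u{2r}\ge-2\varepsilon r\qquad\text{on }Q. \tag{3.2}$$

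Let $p=(x,z)$ satisfy $|x-x_0|\le r$ and $|z-z_0|\le r^2$. Put $p'=p+\eta(\mathbf e+h)$, where $0<\eta\le r^3$ and $|h|\le r^2$. Let $a=1+\eta/(2r)$ and $\sigma=\tau(p)\wedge\sigma_r$. By (2.2),

$$\begin{aligned}u(p')-au(p)\ge{}&\mathbb E\,e^{-\lambda\sigma}\big[u(X_\sigma(p'))-au(X_\sigma(p))\big]\\&+\mathbb E\int_0^\sigma e^{-\lambda t}\big[ag(X_t(p))-g(X_t(p'))\big]dt.\end{aligned}$$

For small $r$ the integrand is at least $\kappa\eta/r$. The first bracket is nonnegative if $\sigma=\tau(p)$. Otherwise it is at least $-K\eta r(\varepsilon+r)$, by (3.2) and because (2.3) gives $X_\sigma(p')=X_\sigma(p)+\eta\mathbf e+O(\eta r^2)$. Now (2.4) yields

$$u(p')-au(p)\ge\frac\eta r\,\big[\kappa-K(\varepsilon+r)\big]\,\mathbb E\sigma .$$

The constants do not depend on $\varepsilon$ or $r$. Choosing both small gives $u(p')\ge u(p)$. □

**4. The smoothness of the value function and the stopping boundary.** Assume (i) and rotate $\mathbf e$ to the last axis of $\mathbb R^d$. Write $p=(y,\xi)$, with $y=x_d$ and $\xi=(x_1,\dots,x_{d-1},z)$. Then $\mathbf C=\{y>b(\xi)\}$ with $b$ Lipschitz. All statements in this section hold near $p_0$.

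We say that $u$ has *boundary expansions of order $s$* if, for each $q\in\partial\mathbf C$, there is a polynomial $P_q$ in $p-q$ such that

$$|u(p)-P_q(p)|\le K|p-q|^s,\qquad p\in\operatorname{cl}(\mathbf C). \tag{4.1}$$

The degrees and the coefficients must be bounded uniformly in $q$. By Proposition 2.3(a) we have $u\le K(y-b(\xi))^2$. Hence (4.1) holds with $s=2$ and $P_q=0$.

LEMMA 4.1 (From the interior to the boundary). *Suppose that $u\in C^s(\mathbf C)$ for a noninteger $s\ge7/4$. Let $\beta$ be noninteger, with*

$$1<\beta\le\frac{s^2}{s+1}=s-1+\frac1{s+1}.$$

*Then $b\in C^\beta$, and $u$ has boundary expansions of order $\beta+1$.*

PROOF. The function $G$ of (3.1) is in $C^{s-1}(\mathbf C)$. By Proposition 2.3(c), the sections of $u$ are uniformly bounded in $C^{s+1}$.

Fix an integer $m>s$ and a short segment $[p,p+mh]\subset\mathbf C$. Its upward translates also lie in $\mathbf C$. The function $f(t)\triangleq\Delta_h^mu(p+t\mathbf e)$ satisfies $|f|\le K|h|^s$ and $\|f\|_{C^{s+1}}\le K$. Comparing $f$ with its Taylor polynomial on $[0,\rho]$ gives

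$$|f'(0)|\le K\big(\rho^{-1}|h|^s+\rho^s\big).$$

Take $\rho=|h|^{s/(s+1)}$. For $w\triangleq\partial_yu$ we obtain $|\Delta_h^mw(p)|\le K|h|^{s^2/(s+1)}$. Thus $w\in C^\beta(\mathbf C)$ by Lemma 2.4.

On the boundary, $\nabla_xu=0$. The Hessian of a section there is therefore $G\,\mathbf n\otimes\mathbf n$, where $\mathbf n$ is the unit normal within that section. Since $b$ is Lipschitz, it follows that $w=0$ and $\partial_yw\ge\kappa$ on $\partial\mathbf C$. Taylor's formula for $w$ between two boundary points shows that $b$ is differentiable, with

$$Db(\xi)=-\frac{D_\xi w}{\partial_yw}\big(b(\xi),\xi\big).$$

Repeated differentiation gives $b\in C^\beta$.

Now fix $q\in\partial\mathbf C$. Let $\bar w$ and $\bar b$ be the Taylor polynomials of degree $\lfloor\beta\rfloor$ of $w$ and $b$ at that point. We compare

$$u(y,\xi)=\int_{b(\xi)}^yw(t,\xi)\,dt\qquad\text{with}\qquad P_q(y,\xi)\triangleq\int_{\bar b(\xi)}^y\bar w(t,\xi)\,dt.$$

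Put $\delta=|p-q|$. Replacing $w$ by $\bar w$ changes the integrand by $O(\delta^\beta)$ on an interval of length $O(\delta)$. Replacing $b$ by $\bar b$ then moves an endpoint by $O(\delta^\beta)$, in a region where $\bar w=O(\delta)$ because $w(q)=0$. Both errors are $O(\delta^{\beta+1})$. □

LEMMA 4.2 (From the boundary to the interior). *If $u$ has boundary expansions of noninteger order $s$, then $u\in C^s(\mathbf C)$.*

PROOF. Fix an integer $m>s+1$, the corresponding $N$ of Lemma 2.2, and a short segment $[p,p+mh]\subset\mathbf C$. Transport the segment by the flow:

$$\gamma_t(a)\triangleq X_t(p+ah),\qquad0\le a\le m.$$

By (2.3), $|\partial_a^j\gamma_t|\le K|h|^j$. Let $\Delta^m$ denote the $m$th difference at $a=0$ with unit step. For a function $f$ that is smooth near the curve,

$$|\Delta^m(f\circ\gamma_t)|\le K|h|^m\max_{1\le j\le m}\ \sup_a|D^jf(\gamma_t(a))|. \tag{4.2}$$

Put $\delta=|h|^{1/N}$, and call $y-b(\xi)$ the *height* of $(y,\xi)$. Let $\sigma$ be the first time at which one of the following occurs:

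1. one of $\gamma_t(0),\gamma_t(1),\dots,\gamma_t(m)$ is in $\mathbf\Gamma$;
2. the height of $\gamma_t(0)$ is at least $\delta$;
3. $t=\delta$ or $|W_t|=\delta^{1/4}$.

Equality holds in (2.2) for all $m+1$ initial points. Using (4.2) for $g$, we get

$$\Delta_h^mu(p)=\mathbb E\big[e^{-\lambda\sigma}\Delta^m(u\circ\gamma_\sigma)\big]+O(|h|^m). \tag{4.3}$$

In the first case, all $m+1$ points are in $\operatorname{cl}(\mathbf C)$ and within $K|h|$ of some $q\in\partial\mathbf C$. By (4.1), and (4.2) for $P_q$, the difference is $O(|h|^s)$.

In the second case, the whole curve is at distance at least $\kappa\delta$ from $\mathbf\Gamma$, because $|h|\le\delta^2$. By Lemma 2.2 and (4.2), the difference is $O(|h|^m\delta^{-N})=O(|h|^{m-1})$.

The third case is unlikely. In each time interval of length $\delta^2$, with a fixed positive probability, the last coordinate of $W$ increases by a large multiple of $\delta$ while the others change by at most $\delta$. Since $b$ is Lipschitz and $B$ is bounded, the height then increases by more than $\delta$. Therefore $\mathbb P\{\sigma=\delta\}\le Ke^{-\kappa/\delta}$. Also, $|W|$ reaches $\delta^{1/4}$ by time $\delta$ with probability at most $Ke^{-\kappa/\sqrt\delta}$. Both bounds are smaller than every power of $|h|$, and $u$ is locally bounded.

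Thus $|\Delta_h^mu(p)|\le K|h|^s$, and Lemma 2.4 applies. □

PROOF OF THEOREM 2.1. It remains to show that (i) implies (iii). The expansions of order $2$ and Lemma 4.2 give $u\in C^{7/4}(\mathbf C)$.

If $s\ge7/4$, then $s^2/(s+1)>1$. Hence Lemmas 4.1 and 4.2 improve $u\in C^s$ to $u\in C^{s'}$ and $b\in C^{s'-1}$, for a noninteger $s'\ge s+1/(2s+2)$. Under iteration these exponents tend to infinity.

The neighborhoods may shrink at each step. However, by Proposition 3.3 and Lemma 3.1, every boundary point in a fixed neighborhood of $p_0$ satisfies (i). The argument applies at each of them, which proves (iii). □

**5. The adaptive Wiener disorder problem.** Now let the observations be a Wiener process in $\mathbb R^d$ that acquires the drift $\Lambda$ at time $\theta$. Let $\lambda,c>0$ and $\pi\in[0,1)$, and assume that the support $I$ of $\nu$ is compact. As in [1], we work under a reference measure. Under it the observation process $W$ has no drift, and $\mathbb E$ denotes the corresponding expectation. Put

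$$L_t(v)\triangleq e^{v\cdot W_t+(\lambda-|v|^2/2)t},\qquad\Phi_t(dv)\triangleq L_t(v)\Big[\Phi_0(dv)+\lambda\int_0^t\frac{ds}{L_s(v)}\,\nu(dv)\Big]. \tag{5.1}$$

Take $\Phi_0=\pi\nu/(1-\pi)$. Jointly with the observations up to time $t$, the events $\{\theta>t\}$ and $\{\theta\le t,\Lambda\in dv\}$ have densities $(1-\pi)e^{-\lambda t}$ and $(1-\pi)e^{-\lambda t}\Phi_t(dv)$. Hence the minimum of (1.1) is $(1-\pi)(1+cV(\Phi_0))$, where

$$V(\Phi)\triangleq\inf_\tau\mathbb E\int_0^\tau e^{-\lambda t}g(\Phi_t)\,dt,\qquad g(\Phi)\triangleq|\Phi|-\frac\lambda c. \tag{5.2}$$

Here $|\Phi|$ is the total mass, and $V$ is defined for every finite initial measure $\Phi$ on $I$.

The function $V$ is an infimum of nondecreasing affine functions, and $-1/c\le V\le0$. So $\mathbf\Gamma=\{V=0\}$ is convex, and it is stable under adding positive measures. Put $m(\Phi)\triangleq\int v\,\Phi(dv)$. The next lemma is proved in the Appendix.

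LEMMA 5.1. *There are $A>\lambda/c$ and $\kappa>0$ with the following properties. Every $\Phi$ with $|\Phi|\ge A$ is in $\mathbf\Gamma$. Every $\Phi\in\mathbf\Gamma$ with $|\Phi|\le A$ satisfies $g(\Phi)\ge\kappa|m(\Phi)|^2$.*

Write $\Phi=e^\zeta\nu$, with $\zeta$ in the space $C(I)$ under the supremum norm, and put $u(\zeta)\triangleq-V(e^\zeta\nu)$. In these coordinates the noise is additive:

$$d\zeta_t(v)=B(\zeta_t)(v)\,dt+v\cdot dW_t,\qquad B(\zeta)(v)\triangleq\lambda-\tfrac12|v|^2+\lambda e^{-\zeta(v)}. \tag{5.3}$$

By (5.1), the flow is $X_t(\zeta)=\log L_t+\log(e^\zeta+\lambda\int_0^tL_s^{-1}ds)$. Consequently,

$$\|DX_t\|\le1,\qquad\|D^jX_t\|\le K_j\qquad\text{for all }t\ge0. \tag{5.4}$$

Nothing is lost by stopping once $|\Phi_t|\ge A$. Hence $|u(\zeta)-u(\zeta')|\le(A/\lambda)(e^{\|\zeta-\zeta'\|}-1)$, and $u$ is Lipschitz. The general theory [17] gives (2.2), and the first entry into $\mathbf\Gamma$ is optimal.

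5.1. *Finitely many drifts.* Suppose that $I=\{v_1,\dots,v_k\}\subset\mathbb R^d\setminus\{0\}$, and regard $\Phi$ as a point of $(0,\infty)^k$. Call a boundary point $\Phi$ *transversal* if $(1+v\cdot a)\Phi$ is an interior point of $\mathbf\Gamma$ for some $a\in\mathbb R^d$.

THEOREM 5.2. *Near every transversal point, the boundary is $C^\infty$ and $V$ is $C^\infty$ in the continuation region up to the boundary. If $v_i\cdot a>0$ for some $a$ and all $i$, then every boundary point in $(0,\infty)^k$ is transversal.*

PROOF. A linear change of variables puts (5.3) in the form (2.1). Choose $a'$ so that the numbers $\alpha_i=v_i\cdot a'$ are distinct and nonzero. The $j$-fold bracket of $B$ with the constant field $(\alpha_i)$ has components $\lambda(-\alpha_i)^je^{-\zeta_i}$. For $j=1,\dots,k$ these vectors are independent, so Hörmander's condition holds.

At a transversal point, convexity provides an open cone in $\mathbf\Gamma$ with axis $(v\cdot a)\Phi$. In logarithmic coordinates this gives condition (ii).

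Suppose that $g(\Phi)=0$. Then $m(\Phi)=0$ by Lemma 5.1, so $g$ also vanishes at the interior point $(1+v\cdot a)\Phi$. This is impossible, because $g\ge0$ on $\mathbf\Gamma$. Thus $g(\Phi)>0$, and Theorem 2.1 applies. The last assertion follows from the monotonicity of $V$. □

The last assertion includes the multichannel problem of [11], in which an unknown set of coordinates acquires a given drift.

5.2. *A Bernoulli drift.* The Wiener counterpart of the model solved in [1] has exactly one point that is not regular. The proof is in the Appendix.

THEOREM 5.3. *Let $d=1$ and $\nu\{1\}=\nu\{-1\}=\frac12$. Every boundary point in $(0,\infty)^2$ is regular, except the one on the diagonal. If $\lambda+c<\sqrt6-2$, smooth fit fails at that point.*

**6. The solution for a general prior.** Let $d=1$, and let $\nu$ be any probability measure on a bounded subset of $(0,\infty)$. Its support $I$ may contain $0$. Put $M=\max I$, $\mathbf e(v)=v$ and $Z=\{\zeta\in C(I):\zeta(M)=0\}$. Derivatives are now in the sense of Fréchet.

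THEOREM 6.1. *There is a $C^\infty$ function $\gamma:Z\to\mathbb R$ such that*

$$\mathbf\Gamma=\{z+x\mathbf e:\ z\in Z,\ x\ge\gamma(z)\}.$$

*The function $u$ is $C^\infty$ in $\mathbf C$ up to the boundary, and*

$$\tfrac12D^2u[\mathbf e,\mathbf e]+Du[B]-\lambda u=g\ \text{ in }\mathbf C,\qquad u=0,\ Du=0\ \text{ on }\partial\mathbf C. \tag{6.1}$$

Lemma 2.2 is no longer available. We use (5.4) in its place and treat the whole boundary at once. Since $B$ is unbounded, the constants must be tracked. Put $\omega(\zeta)\triangleq1+\|e^{-\zeta}\|$. Call an estimate *tame* if, for some $N$, it holds with constant $K\omega(q)^N$ on the ball of radius $\kappa\omega(q)^{-N}$ about every $q\in\partial\mathbf C$. All derivatives of $B$ and $g$ have tame bounds.

PROOF. *Step 1: the Lipschitz graph.* As $x$ runs over $\mathbb R$, the measure $e^{z+x\mathbf e}\nu$ increases and its mass runs over $(0,\infty)$. This defines $\gamma(z)$.

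Let $\zeta\in\mathbf\Gamma$, $\Phi=e^\zeta\nu$, $0<\varepsilon=\|h\|\le1$ and $\eta\ge3A\varepsilon/m(\Phi)$. Then

$$e^{\zeta+\eta\mathbf e+h}\nu\ \ge\ (1-\varepsilon)\Phi+\varepsilon\cdot\frac{\eta}{3\varepsilon}\,v\Phi .$$

The measure $\eta v\Phi/(3\varepsilon)$ has mass at least $A$. By convexity and monotonicity, $\zeta+\eta\mathbf e+h\in\mathbf\Gamma$. Since $m(\Phi)\ge\kappa/\omega(\zeta)$, the function $\gamma$ has a tame Lipschitz bound. Lemma 5.1 also gives

$$g\ge\kappa\,\omega^{-2}\qquad\text{on }\partial\mathbf C. \tag{6.2}$$

As in Lemma 3.2, (2.2) and Lipschitz continuity give $\partial_x^2u\le K\omega$ in distributions, on each line near the boundary. Since $u=0$ for $x\ge\gamma(z)$, we get $u\le K\omega\,(x-\gamma(z))^2$. Thus $u$ has tame boundary expansions of order $2$, with $P_q=0$.

*Step 2: Hölder spaces.* Lemma 2.4 remains valid in $C(I)$. To bound $D^jf(p)[h_1,\dots,h_j]$, or its difference at $p$ and $p'$, restrict $f$ to the affine space through $p$ spanned by $\mathbf e,p'-p,h_1,\dots,h_j$. Its dimension is at most $s+2$, so the constants are uniform. The resulting forms are multilinear, and they are bounded and Hölder in operator norm. They are therefore Fréchet derivatives. By an affine rescaling, the constants depend polynomially on the Lipschitz constant and the inverse radius. So the lemma preserves tameness.

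*Step 3: from the boundary to the interior.* Suppose that $u$ has tame boundary expansions of noninteger order $s$. Fix an integer $m>s$ and a segment $[\zeta,\zeta+mh]\subset\mathbf C$ with $\|h\|\le1$. Put $\sigma=\min_{0\le j\le m}\tau(\zeta+jh)$.

Before $\sigma$, the masses along the transported segment are at most $Ae^m$. Apply (2.2) at $\sigma\wedge T$, use (5.4), and let $T\to\infty$. This gives (4.3), with no contribution from $\{\sigma=\infty\}$. On $\{\sigma<\infty\}$ we are in the first case of Lemma 4.2. Hence

$$|\Delta_h^mu(\zeta)|\le K\|h\|^s\,\mathbb E\sup_{t\ge0}e^{-\lambda t}\omega(X_t(\zeta))^N \tag{6.3}$$

for some $N$. If the transported segment is longer than the radius of the expansion, the same bound follows from $0\le u\le1/c$ after increasing $N$.

In (5.1), keep only the initial term when $t\le1$, and only the integral over $[t-1,t]$ when $t>1$. This shows that

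$$\omega(X_t(\zeta))\le K\omega(\zeta)\exp\Big(M\sup_{(t-1)^+\le t'\le t}|W_t-W_{t'}|\Big).$$

Summing over unit time intervals bounds the expectation in (6.3) by $K\omega(\zeta)^N$. By Step 2, $u$ is locally $C^s$ throughout $\mathbf C$, with tame bounds up to the boundary.

*Step 4: from the interior to the boundary.* Suppose that $u$ has tame $C^s$ bounds for a noninteger $s\ge7/4$. Then $Du=0$ on $\partial\mathbf C$ by Step 1. At a point of $\mathbf C$, stop on leaving a small ball and expand the drift in (2.2) to first order. This gives

$$\mathbb Eu(\zeta+W_t\mathbf e)-u(\zeta)=t\,\big(g+\lambda u-Du[B]\big)(\zeta)+o(t),$$

locally uniformly on each line parallel to $\mathbf e$. Thus $\partial_x^2u=2(g+\lambda u-Du[B])$ in $\mathbf C$. Two integrations give tame $C^{s+1}$ bounds on these lines.

The proof of Lemma 4.1 now applies, with $y=-x$ and $b=-\gamma$. It uses only Lemma 2.4, finitely many products and compositions, and division by $\partial_x^2u=2g$ on the boundary. By Step 2 and (6.2), its conclusions are tame.

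Starting from Step 1, alternate Steps 3 and 4 as in the proof of Theorem 2.1. This gives smoothness of every order, together with (6.1). □

**7. The Poisson problem: a corner in the stopping boundary.** Let the rate of a Poisson process change from $\mu>1$ to $\mu-1$ or $\mu+1$, with equal probabilities. We multiply the coordinates and the value function of [1] by $c/(\lambda\sqrt2)$. Between arrivals, the statistic $p=(x,y)$ then follows the flow $\psi_t$ of

$$\dot x=(1+\lambda)x+c/2,\qquad\dot y=-(1-\lambda)y+c/2.$$

At an arrival it jumps to $Sp=((1-1/\mu)x,(1+1/\mu)y)$. Put $v_0=0$ and

$$\begin{gathered}G_n(p)\triangleq x+y-1+\mu v_n(Sp),\qquad J_n(t,p)\triangleq\int_0^te^{-(\lambda+\mu)s}G_n(\psi_sp)\,ds,\\ v_{n+1}(p)\triangleq\inf_{t\ge0}J_n(t,p).\end{gathered}\tag{7.1}$$

By [1, Section 5], the functions $v_n$ are concave and nondecreasing in each argument, and take values in $[-1/\lambda,0]$. They decrease to the value function $V=v_\infty$, with error at most $\lambda^{-1}(\mu/(\lambda+\mu))^n$, and (7.1) also holds for $n=\infty$. On $\{v_{n+1}<0\}$, let $r_n(p)$ be the smallest minimizer in (7.1).

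Conjecture 11.18 of [1] makes two assertions:

- each function $t\mapsto G_n(\psi_tp)$ is strictly increasing, possibly after an initial interval of strict decrease;
- each $r_n$ is continuous on $\{v_{n+1}<0\}$.

THEOREM 7.1. *Let $\lambda=5/9$, and let $\mu-1>0$ and $c>0$ be sufficiently small. Then both assertions fail for every $n\ge1$. Moreover, $V$ is not differentiable at some point of the open continuation region, and the optimal stopping boundary has a corner in $(0,\infty)^2$.*

PROOF. The recursion (7.1) makes sense for $\mu\ge1$ and $c\ge0$, and the listed properties follow from it by induction and contraction. Since $G_n$ is bounded below, restricting the infimum to $t\le T$ changes it by $O(e^{-T})$. Hence $v_n(p)$ is jointly continuous in $p,\mu,c$ and $n\in\{1,2,\dots,\infty\}$. We first take $\mu=1$ and $c=0$.

*Step 1: the limiting problem.* Here $S(x,y)=(0,2y)$. Put $w_n(y)=-v_n(0,y)$. On the line $x=0$, the function $G_n$ decreases along the flow, so the infimum is attained at $0$ or $\infty$. Therefore

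$$w_{n+1}(y)=\Big(\frac9{14}-\frac y2+I_n(y)\Big)^+,\qquad I_n(y)\triangleq\int_0^\infty e^{-14t/9}w_n(2ye^{-4t/9})\,dt.$$

For $n\ge1$, let $2y_n$ be the smallest zero of $w_n$. Convexity gives $w_\infty(y)\le\frac95(1-y/(2y_\infty))^+$. It follows that

$$I_n(y)\le\tfrac9{35}(y_\infty/y)^{7/2}\ \text{ for }y\ge y_\infty,\qquad\tfrac9{14}\le y_n\le y_\infty\le\tfrac9{14}+\tfrac9{35}2^{-7/2}<\tfrac23 .$$

The quantity $a=xy^{7/2}$ is constant along the flow, and

$$G_n=y^{-7/2}\big(a-H_n(y)\big),\qquad H_n(y)\triangleq y^{7/2}\big(1-y+w_n(2y)\big).$$

For $1\le n\le\infty$, the function $H_n$ has the following properties.

(a) On $[y_n,\infty)$ it equals $y^{7/2}(1-y)$. It increases up to $y=7/9$, where it exceeds $0.09$, and then decreases.

(b) Its left derivative at $y_n$ is at most $y_n^{5/2}[\frac72(1-y_n)-2y_n]$, because $I_{n-1}$ is nonincreasing. This is negative, since $y_n\ge\frac9{14}>\frac7{11}$.

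(c) On $[0,y_n]$ it is less than $0.09$. For $y\le\frac13$ it is at most $\frac{14}5\,3^{-7/2}<0.06$. For $\frac13\le y\le y_n$,
$$H_n(y)\le y^{7/2}\big(\tfrac{23}{14}-2y\big)+\tfrac9{35}\,3^{-7/2}<0.077+0.006.$$

Put $a_1=H_n(y_n)$ and $a_2=\max_{[0,y_n]}H_n$, so that $0<a_1<a_2<0.09$. For $a\in[a_1,a_2]$, let $p_a$ be the point with $y=7/9$ and $xy^{7/2}=a$. Let $t_1$ be the time at which $y$ reaches $y_n$. Denote the infima of $J_n(\cdot,p_a)$ over $[0,t_1]$ and $[t_1,\infty)$ by $m_-(a)$ and $m_+(a)$. We claim that

$$v_{n+1}(p_a)<\min\{0,J_n(t_1,p_a)\},\qquad m_+(a_1)<m_-(a_1),\qquad m_-(a_2)<m_+(a_2). \tag{7.2}$$

Indeed, $G_n(p_a)<0$. If $a>a_1$, then $G_n>0$ at time $t_1$, so $t_1$ is not a minimizer. If $a=a_1$, then $J_n$ strictly decreases until after $t_1$, by (a) and (b). If $a=a_2$, then $J_n$ is nondecreasing after $t_1$.

For $n=\infty$ we also follow the flow backward. Put

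$$\ell_a(s)\triangleq V(p_a)+\int_{-s}^0e^{-(\lambda+\mu)t}G_\infty(\psi_tp_a)\,dt.$$

By (a), $G_\infty(\psi_{-s}p_a)$ changes sign once as $s$ increases, and it tends to $+\infty$. Hence there is $s_0$ such that, for all $a\in[a_1,a_2]$ and $s\in[0,s_0]$,

$$\ell_a(s_0)>0,\qquad\psi_{-s}p_a\in(0,\infty)^2,\qquad\max\{G_\infty(\psi_{-s}p_a),-\ell_a(s)\}>0. \tag{7.3}$$

*Step 2: the conjecture.* Keep the points $p_a$ and the times $t_1,s_0$ fixed. The strict inequalities (7.2) and (7.3) persist under small changes of the parameters. By compactness of $\{1,2,\dots,\infty\}$, one neighborhood of $(\mu,c)=(1,0)$ serves all $n$. Fix $\mu>1$ and $c>0$ in it.

By (7.2), $r_n(p_{a_2})<t_1<r_n(p_{a_1})$, whereas $r_n(p_a)$ never equals $t_1$. So $r_n$ is discontinuous. Also, $m_-(a)=m_+(a)$ for some $a$. At $p=p_a$ the function $J_n(\cdot,p)$ then has two minimizers $0<r'<r''$, which are finite because $G_n(\psi_tp)\to\infty$. The first assertion of the conjecture allows at most one positive minimizer, so it fails too.

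*Step 3: the corner.* Take $n=\infty$. The concave functions $J_\infty(r',\cdot)$ and $J_\infty(r'',\cdot)$ majorize $V$ and touch it at $p$. If $V$ were differentiable at $p$, both would be differentiable there with the same gradient. But their difference increases in $x$ at a rate bounded away from zero. So $V$ is not differentiable at $p$.

Let $s_*$ be the first zero of $\ell_a$, and put $p_*=\psi_{-s_*}p$. By (7.3), $G_\infty(p_*)>0$. Up to a positive factor, $J_\infty(t,p_*)$ equals $-\ell_a(s_*-t)$ for $t\le s_*$, and equals $J_\infty(t-s_*,p)-V(p)$ for $t\ge s_*$. It is therefore nonnegative, and it vanishes at $t=s_*+r'$ and $t=s_*+r''$. Since $V(\psi_{-s}p)<0$ for $0\le s<s_*$, the point $p_*$ lies on the stopping boundary.

The concave functions $F'=J_\infty(s_*+r',\cdot)$ and $F''=J_\infty(s_*+r'',\cdot)$ vanish at $p_*$ and are nonnegative on the stopping region. Their supergradients at $p_*$ are thus inward normals. Because $G_\infty$ vanishes at each positive minimizing time, both functions have derivative $-G_\infty(p_*)$ along the flow at $p_*$. So all these supergradients have the same nonzero inner product with the flow vector.

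If the normal direction were unique, the supergradients would all coincide. This is impossible, because $F''-F'$ increases in $x$ at a positive rate. □

## APPENDIX: PROOFS OF SELECTED RESULTS

PROOF OF LEMMA 2.2. The equality in (2.2) gives $(\mathcal A-\lambda)u=g$ in distributions on $\mathbf C$. Hörmander's theorem makes $u$ smooth there.

We use the subelliptic estimate behind that theorem [13, Section 22.2]. There is $\varepsilon>0$ such that, for each $s\ge0$ and all smooth $f$ supported in a fixed small ball about $p_0$,

$$N_{s+\varepsilon}(f)\le K_s\big(\|(\mathcal A-\lambda)f\|_{H^s}+\|f\|_{H^s}\big),\qquad N_s(f)\triangleq\|f\|_{H^s}+\|\nabla_xf\|_{H^s}.$$

Let $\delta=\operatorname{dist}(p,\mathbf\Gamma)$. Take cutoffs $\chi,\chi'$ supported within $\delta/2$ of $p$, with $\chi'=1$ near the support of $\chi$, and with $j$th derivatives of size $O(\delta^{-j})$. Since

$$(\mathcal A-\lambda)(\chi u)=\chi g+\nabla_x\chi\cdot\nabla_xu+u\,\mathcal A\chi,$$

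we have $N_{s+\varepsilon}(\chi u)\le K\delta^{-s-3}(1+N_s(\chi'u))$. Lipschitz continuity gives $N_0(\chi'u)\le K/\delta$. Finitely many iterations with nested cutoffs, followed by Sobolev's embedding, finish the proof. □

PROOF OF LEMMA 5.1. Before $\sigma_1$ we have $e^{-\lambda t}|\Phi_t|\ge\kappa|\Phi|$. By (2.4),

$$\mathbb E\int_0^\tau e^{-\lambda t}dt\le\mathbb E[\tau\wedge\sigma_1]+\lambda^{-1}\mathbb P\{\sigma_1<\tau\}\le K\,\mathbb E[\tau\wedge\sigma_1].$$

The expectation in (5.2) is therefore at least $(\kappa|\Phi|-K)\,\mathbb E[\tau\wedge\sigma_1]$. This gives $A$.

Let $\Phi\in\mathbf\Gamma$ with $|\Phi|\le A$, and write $m(\Phi)=|m|\mathbf e$ with $|\mathbf e|=1$. Until $|W|$ reaches $1$, (5.1) gives

$$e^{-\lambda t}g(\Phi_t)=g(\Phi)+|m|\,\mathbf e\cdot W_t+O(|W_t|^2+t).$$

Let $\sigma$ be the first time that $\mathbf e\cdot W$ leaves $(-2\delta,\delta)$ or $|W|$ reaches $1$. The latter happens first with probability $O(\delta^j)$ for every $j$. Hence

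$$\mathbb E\sigma=2\delta^2+O(\delta^4),\qquad\mathbb E\int_0^\sigma\mathbf e\cdot W_t\,dt=\tfrac13\mathbb E(\mathbf e\cdot W_\sigma)^3=-\tfrac23\delta^3+O(\delta^4).$$

The remainder contributes $O(\mathbb E\sigma^2)=O(\delta^4)$. The cost of $\sigma$ is nonnegative, so $g(\Phi)\ge|m|\delta/3-K\delta^2$. Take $\delta$ to be a small multiple of $|m|$, or let $\delta\downarrow0$ if $m=0$. □

PROOF OF THEOREM 5.3. Write $\phi_\pm=\Phi\{\pm1\}$ and $V_\pm=\partial V/\partial\phi_\pm$. Hörmander's condition was checked in Theorem 5.2, so $V$ is smooth in $\mathbf C$. The cost of the optimal time $\tau$ is an affine function of the initial state that touches $V$ from above. Thus

$$V_\pm=\mathbb E\int_0^\tau e^{-\lambda t}L_t(\pm1)\,dt\qquad\text{in }\mathbf C.$$

Set $V_\pm=0$ on $\mathbf\Gamma$. By the Markov property, the processes

$$e^{-\lambda t}L_t(\pm1)V_\pm(\Phi_t)+\int_0^te^{-\lambda s}L_s(\pm1)\,ds, \tag{A.1}$$

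stopped at $\tau$, are martingales.

The derivative of $V$ in the noise direction is $U\triangleq\phi_+V_+-\phi_-V_-$. Concavity gives $|U|\le V(\Phi)-V(0)\le1/c$. By (5.1), $\Phi_t\{\pm1\}/L_t(\pm1)$ has time derivative $\lambda/(2L_t(\pm1))$. The product rule and (A.1) then show that

$$e^{-\lambda t}U(\Phi_t)+\int_0^te^{-\lambda s}\Big[\phi_+-\phi_-+\frac\lambda2(V_--V_+)\Big](\Phi_s)\,ds$$

is a local martingale up to $\tau$.

By symmetry, $U=0$ on the diagonal. By symmetry and concavity, $V_-\ge V_+$ where $\phi_+>\phi_-$. Let $\rho$ be the minimum of $\tau$ and the hitting time of the diagonal. We conclude that

$$U(\Phi)\ge\mathbb E\int_0^\rho e^{-\lambda t}(\phi_+-\phi_-)(\Phi_t)\,dt\ge0\qquad\text{if }\phi_+>\phi_-. \tag{A.2}$$

Fix a boundary point $q$ with $\phi_+>\phi_-$, and a small $r$. Near $q$, (A.2) gives $U\ge\kappa\,\mathbb E[\tau\wedge\sigma_r]$. On the other hand, (A.1), (2.4) and local Lipschitz continuity give $0\le V_\pm\le K\,\mathbb E[\tau\wedge\sigma_r]$. So $U\ge\kappa|\nabla V|$ in $\mathb C$ near $q$, and $V$ is nondecreasing in an open cone of directions about the noise direction. This gives condition (ii). Lemma 5.1 gives $g(q)>0$, so $q$ is regular. The other half of the boundary is symmetric.

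By monotonicity, exactly one boundary point $q_*$ lies on the diagonal. By (A.2) and symmetry, the section of $u$ through $q_*$ vanishes identically. Hence $q_*$ is not regular, and by Lemma 3.2 smooth fit fails there if $g(q_*)>0$. It remains to show that the diagonal point with $g=0$ lies in $\mathbf C$.

Starting there, (5.1) gives, for $t\le\sigma_1$,

$$e^{-\lambda t}g(\Phi_t)=\frac\lambda{2c}\big(W_t^2-\alpha t\big)+O\Big(\big(t+\sup_{s\le t}W_s^2\big)^2\Big),\qquad\alpha\triangleq1-2(\lambda+c).$$

Davis [8] proved that the infimum of $\mathbb EW_\sigma^4/\mathbb E\sigma^2$, over stopping times with $0<\mathbb E\sigma^2<\infty$, is $(3-\sqrt6)^2$. The hypothesis $\lambda+c<\sqrt6-2$ says that $3\alpha$ exceeds this number. By truncation, there is a bounded $\sigma$, with $W$ bounded up to $\sigma$, such that

$$\mathbb E\int_0^\sigma(W_t^2-\alpha t)\,dt=\tfrac16\mathbb EW_\sigma^4-\tfrac\alpha2\mathbb E\sigma^2<0.$$

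Rescale this stopping time by $\delta$ in space and $\delta^2$ in time. Its cost in (5.2) is $-\kappa\delta^4+O(\delta^6)$, which is negative for small $\delta$. □
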